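\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[top=3cm,bottom=3.5cm,left=2.5cm,right=2.5cm]{geometry}

\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\P{{\mathbb P}}
\def\E{{\mathbb E}}
\def\EE{{\mathbf E}}
\def\cA{{\mathcal A}}
\def\cC{{\mathcal C}}
\def\cE{{\mathcal E}}
\def\cF{{\mathcal F}}
\def\cT{{\mathcal T}}
\def\one{{\mathbf 1}}
\def\lr{\leftrightarrow}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Bounded crossing probabilities imply quasi-multiplicativity\\ and box crossing in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study critical bond percolation on $\Z^d$ under the single assumption that annulus crossing probabilities stay bounded away from $1$, as is expected for $d<6$. We prove that crossing probabilities are then quasi-multiplicative, which answers at criticality a question of Basu and Sapozhnikov. We also obtain Russo--Seymour--Welsh bounds for boxes of every shape, and hyperscaling relations up to constants, without assuming that any exponent exists. Planarity is replaced by a new correlation inequality for the two-point function, which holds unconditionally on every finite graph.
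\end{abstract}

\section{Introduction}

Let $d\geq2$ and let $|\cdot|$ be the $\ell^1$ norm on $\Z^d$. For $v\in\Z^d$ and real $r,R\geq0$, put
\[
B(v,r)=\{x:|x-v|\leq r\},\qquad S(v,r)=\{x:|x-v|=\lfloor r\rfloor\},
\]
\[
A(v,r,R)=\{x:r\leq|x-v|\leq R\}.
\]
We omit $v$ when $v=0$. The set of vertices within distance $r$ of a set $\Lambda$ is denoted by $\Lambda^r$.

Let $\P$ be Bernoulli bond percolation on $\Z^d$ at $p=p_c$, and $C(0)$ the open cluster of the origin. We write ``$X\lr Y$ in $Z$'' if an open path with all vertices in $Z$ joins $X$ to $Y$. Let $\tau(x,y)$ and $\tau(x,y,z)$ be the probabilities that the listed vertices lie in one cluster, and let
\[
\pi(r)=\P[0\lr S(r)],\qquad \pi(r,R)=\P[B(r)\lr S(R)].
\]
Note that $\pi(r)=1$ for $r<1$ and $\pi(r,R)=1$ for $r\geq R$. We write $f\asymp g$ if $f/g$ is bounded away from $0$ and $\infty$.

\medskip

This paper asks whether two long open paths can be joined at a bounded cost. Basu and Sapozhnikov \cite{BS} formulated this as {\it quasi-multiplicativity}: there is $c>0$ such that
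\begin{equation}\label{eq:QM}
\P[X\lr Y\text{ in }Z]\geq c\,\P[X\lr S(2m)\text{ in }Z]\;\P[Y\lr S(2m)\text{ in }Z]
\end{equation}
for all integers $m\geq1$, finite $Z\supseteq A(m,4m)$, $X\subset Z\cap B(m)$ and $Y\subset Z\setminus B(4m)$. They used it to construct Kesten's incipient infinite cluster \cite{K86}, and conjectured that it holds for $d<6$.

In the plane, \eqref{eq:QM} follows from the Russo--Seymour--Welsh (RSW) theorem \cite{R78,SW78}. On slabs, RSW bounds were proved in \cite{BS15,NTW15} and \eqref{eq:QM} in \cite{BS}. These proofs use that paths whose planar projections cross must come within a bounded distance of each other. Nothing of the kind is true on $\Z^3$.

The usual hypothesis in dimensions below six is that of Borgs, Chayes, Kesten and Spencer \cite{BCKS}: critical crossing probabilities do not approach $1$. It provides closed surfaces, and it is not clear that it gives any way to join open paths. Basu and Sapozhnikov asked whether \eqref{eq:QM} follows from the assumptions of \cite{BCKS}, or from a lower bound on the probability that an annulus has exactly one crossing cluster \cite[Comment~5]{BS}. We answer both questions affirmatively, and show that either assumption also gives the RSW theorem. Here a {\it crossing cluster} of $A(m,2m)$ is a cluster of the configuration restricted to $A(m,2m)$ which meets $S(m)$ and $S(2m)$.

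\begin{itemize}
\item[{\bf (H)}] (Bounded crossing probabilities) There are an integer $K\geq2$ and $\varepsilon>0$ such that $\pi(n,Kn)\leq1-\varepsilon$ for all integers $n\geq1$.
\item[{\bf (U)}] (Uniqueness with positive probability) The probability that $A(m,2m)$ has at most one crossing cluster is bounded away from $0$, uniformly in $m\geq1$.
\end{itemize}

\begin{theorem}\label{thm:main}
Let $d\geq2$. The assumptions (H) and (U) are equivalent, and they imply the following.
\begin{itemize}
\item[(a)] The quasi-multiplicativity inequality \eqref{eq:QM} holds.
\item[(b)] If $\Omega\subset\R^d$ is bounded, open and connected, and $O,O'\subset\Omega$ are open and nonempty, then
\[
\liminf_{N\to\infty}\P[NO\lr NO'\text{ in }N\Omega]>0 .
\]
For any $a_1,\dots,a_d>0$, the probability that $\prod_i[0,a_iN]$ is crossed in the first coordinate direction stays bounded away from $0$ and $1$ as $N\to\infty$.
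\item[(c)] Uniformly in $x\in\Z^d$ and $n\geq1$,
\[
\tau(0,x)\asymp\pi(|x|)^2\qquad\text{and}\qquad \P\big[|C(0)|\geq n^d\pi(n)\big]\asymp\pi(n).
\]
\end{itemize}
\end{theorem}

Our second result is the tool that joins paths. It needs no assumption.

\begin{theorem}\label{thm:glue}
Consider independent bond percolation on a finite graph, with arbitrary edge probabilities. For all vertices $x,y$ and every nonnegative function $h$ on the vertices,
\begin{equation}\label{eq:glue}
\Big(\sum_a h(a)\,\tau(x,a)\,\tau(a,y)\Big)^2\leq 40\,\tau(x,y)\sum_{a,b}h(a)h(b)\,\tau(x,a)\,\tau(a,b)\,\tau(b,y).
\end{equation}
\end{theorem}

\paragraph{Comments on Theorem~\ref{thm:main}:}
\begin{enumerate}
\item
We do not prove (H) for $d=3,4,5$, where it is an open conjecture. It fails in high dimensions \cite{A97}. Read without assumptions, the theorem is a dichotomy: in each dimension, either $\limsup_n\pi(n,Kn)=1$ for every $K$, or (a)--(c) all hold.
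\item
The hypothesis of \cite{BCKS} concerns crossings of $[0,n]\times[0,3n]^{d-1}$ in the short direction. It implies (H) by the FKG inequality, since a path from $[n,2n]^d$ to the complement of $[0,3n]^d$ crosses one of $2d$ such boxes. The converse is contained in (b). Hyperscaling is derived in \cite{BCKS} under the further assumption that the one-arm exponent exists. Part (c) does not need this.
\item
To our knowledge, (a) and (b) were not known to follow from (H) for any $d\geq3$. For other models, Cai and Ding \cite{CD} proved the analogue of the conjecture of \cite{BS} for the metric graph Gaussian free field, and Hutchcroft \cite{H25} proved hyperscaling for long-range percolation in low effective dimension.
\end{enumerate}

\paragraph{Comments on Theorem~\ref{thm:glue}:}
\begin{enumerate}
\setcounter{enumi}{3}
\item
If $h$ is supported on one vertex, \eqref{eq:glue} is the FKG bound $\tau(x,y)\geq\tau(x,a)\tau(a,y)$, up to the constant. The content of \eqref{eq:glue} is that the contributions of different junctions $a$ can be added, as they can for the Green function of a random walk.
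\item
Kozma and Nitzan \cite{KN} reduced the absence of percolation at $p_c$ to the inequality $\tau(x,y)\geq\P[x\lr\Lambda]\min_{a\in\Lambda}\tau(a,y)$, which has recently been proved; see \cite{BR} for a proof and its history. We do not use it. In our setting $\Lambda$ has order $n^d$ vertices at distance of order $n$ from $x$ and $y$, and $\tau(x,a)\asymp\tau(a,y)\asymp\pi(n)^2$ on $\Lambda$. The FKG inequality then bounds $\tau(x,y)$ below by order $\pi(n)^4$, the Kozma--Nitzan inequality by $\pi(n)^3$, and \eqref{eq:glue} by the correct order $\pi(n)^2$. Above six dimensions, a similar role is played by the reversed Simon--Lieb inequalities of \cite{DCP,PS}.
\item
We use Gladkov's inequality \cite[Theorem~1.1]{G24}: for independent bond percolation on any graph and any vertices $a,b,c$,
\begin{equation}\label{eq:gladkov}
\tau(a,b,c)^2\leq8\,\tau(a,b)\,\tau(a,c)\,\tau(b,c).
\end{equation}
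The idea of studying conditional connection probabilities along a randomly ordered depth-first search is also taken from \cite{G24}.
\end{enumerate}

We now outline the proofs. Explore the cluster of $x$ by depth-first search. Give each vertex $a$ of the cluster a weight, namely the conditional probability of $x\lr a$ at the moment when the search discovered the last common ancestor of $a$ and $y$. This weight vanishes unless $x\lr y$, and its mean is exactly $\tau(x,a)\tau(a,y)$; see Lemma~\ref{l:tel}. Theorem~\ref{thm:glue} is the second moment method for a sum of such weights.

To apply it to arbitrary sets $X$ and $Y$, we must rule out that the cluster of $X$ is unusually thin. Proposition~\ref{p:vol} shows that a cluster crossing a shell of width $n$ has expected volume at least of order $n^d\pi(n)$, whatever its source. The proof is a second moment argument with weights spread along the crossing path, in the spirit of the capacity bounds of Lyons \cite{L92}. It bounds the best constant at scale $n$ by a small multiple of the best constants at smaller scales, plus a bounded term. Finally, Theorem~\ref{thm:glue} gives a mean value inequality for $a\mapsto\P[X\lr a]$. Iterating it spreads the volume evenly in space (Proposition~\ref{p:harnack}), and one more application of Theorem~\ref{thm:glue} joins $X$ to $Y$.

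Throughout, $c$ and $C$ are positive constants which may change from line to line. They depend only on $d$, $K$, $\varepsilon$ and the parameters fixed in the statement being proved.

\section{Proof of Theorem~\ref{thm:glue}}\label{s:glue}

We first describe the search, which is used again in Section~\ref{s:vol}. Consider independent bond percolation on a finite graph $G$, possibly with multiple edges, with a root $x$. The root is discovered first. When a vertex is discovered, its edges to undiscovered vertices are put in an independent uniformly random order. At each step we take the most recently discovered vertex that has an unexamined edge to an undiscovered vertex, and examine the first such edge. If the edge is open, its other end is discovered.

The search lists the cluster $\cC$ of $x$ as $z_0=x,z_1,\dots,z_T$, and the examined open edges form a spanning tree of $\cC$ rooted at $x$. Let $\cT_t$ consist of $z_t$ and its descendants, with $\cT_t=\emptyset$ for $t>T$. For $1\leq t\leq T+1$ let
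\[
G_t=G\setminus\{z_0,\dots,z_{t-1}\},
\]
and let $G_t=G_{T+1}$ for larger $t$. Let $\cF_t$ record the search up to the discovery of $z_t$, not including the order chosen at $z_t$. For $t>T$ it records the whole search. We use two standard properties.
\begin{itemize}
\item[(S1)] Given $\cF_t$, the unexamined edges are independent with their original probabilities. They include all edges of $G_t$.
\item[(S2)] For $1\leq t\leq T$, the set $\cT_t$ is the cluster of $z_t$ in $G_t$, and its vertices are discovered consecutively. The subtrees of the children of $z_t$ are distinct clusters of $G_{t+1}$.
\end{itemize}

Let $\cE$ be a {\it connection event for $a$}: either the event that some given vertices, one of which is $a$, lie in one cluster, or the event that $a$ is connected to a given set. Let $\sigma(\cE)$ be the time $t\geq1$ such that $\cE$ occurs in $G_t$ but not in $G_{t+1}$, and $\sigma(\cE)=0$ if there is no such time. For events of the first kind we write $\sigma(a,y)$ or $\sigma(a,b,y)$. By (S2), this time equals $t\geq1$ exactly when the listed vertices lie in $\cC$ and their last common ancestor is $z_t$. Let $q_t(\cE)$ be the probability of $\cE$ for percolation on $G_t$. Note that $q_1(\cE)$ is deterministic.

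\begin{lemma}\label{l:tel}
Let $\psi\geq0$ be a bounded random variable, $\cE$ a connection event for $a$, and $r\geq1$ a stopping time. Then
\begin{equation}\label{eq:tel1}
\E\Big[\sum_{t\geq r}\E[\psi\,|\,\cF_t]\,\one_{\{\sigma(\cE)=t\}}\,\Big|\,\cF_r\Big]\leq\E[\psi\,|\,\cF_r]\;q_1(\cE).
\end{equation}
If $\psi=0$ whenever $a\notin\cC$, then
\begin{equation}\label{eq:tel2}
\E\Big[\sum_{t\geq1}\E[\psi\,|\,\cF_t]\,\one_{\{\sigma(\cE)=t\}}\Big]=\E[\psi]\;q_1(\cE).
\end{equation}
\end{lemma}

\begin{proof}
Both $G_t$ and $G_{t+1}$ are $\cF_t$-measurable, so (S1) gives $\P[\sigma(\cE)=t\,|\,\cF_t]=q_t-q_{t+1}$. Hence the left side of \eqref{eq:tel1} equals
\[
\E\Big[\psi\sum_{t\geq r}(q_t-q_{t+1})\,\Big|\,\cF_r\Big]=\E[\psi\,(q_r-q_{T+1})\,|\,\cF_r].
\]
Now use that $q_r\leq q_1$, and that $q_{T+1}=0$ if $a\in\cC$.
\end{proof}

Write $a\prec y$ if $t=\sigma(a,y)\geq1$ and either $z_t\in\{a,y\}$, or $a$ is discovered before $y$. If all vertices other than the root have degree at most $\Delta$, then for $t\geq1$,
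\begin{equation}\label{eq:order}
\P[\sigma(a,y)=t,\ a\prec y\,|\,\cF_t]\geq\frac1{\Delta-1}\,\P[\sigma(a,y)=t\,|\,\cF_t].
\end{equation}
Indeed, $\cF_t$ and the configuration determine whether $\sigma(a,y)=t$. If this holds and $z_t\notin\{a,y\}$, some open edge leads from $z_t$ to the cluster of $a$ in $G_{t+1}$. This edge comes first in the order at $z_t$ with probability at least $1/(\Delta-1)$.

\begin{proof}[Proof of Theorem~\ref{thm:glue}]
Replace each vertex by a path of edges that are open with probability one, attach its original edges to different vertices of the path, and keep its weight $h$ on one of them. Then attach a new leaf to the path of $x$ by another such edge, and call this leaf $x$. Thus we may assume that all degrees are at most $3$, and that $x$ is a leaf with $h(x)=0$ and $x\neq y$. Removing $x$ does not change connections between other vertices.

Let $U_t(a)=\P[a\in\cC\,|\,\cF_t]$ and
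\[
\varphi_a=\one_{\{a\prec y\}}\,U_{\sigma(a,y)}(a),\qquad \Phi=\sum_ah(a)\varphi_a .
\]
Let $I_1$ be the sum on the left of \eqref{eq:glue} and $I_2$ the sum on the right. By \eqref{eq:order} and \eqref{eq:tel2}, $\E[\Phi]\geq I_1/2$. Since $\Phi=0$ unless $x\lr y$, by the Cauchy--Schwarz inequality it suffices to prove that
\begin{equation}\label{eq:second}
\E[\Phi^2]\leq10\,I_2 .
\end{equation}

Let $a\prec y$ and $b\prec y$, with $t=\sigma(a,y)\leq s=\sigma(b,y)$. Then $\sigma(a,b,y)=t$. If $t=s$, then $\varphi_a\varphi_b=U_t(a)U_t(b)$. If $t<s$, let $z_r$ be the child of $z_t$ with $y\in\cT_r$. Then $a\in\{z_t,\dots,z_{r-1}\}$, $z_s\in\cT_r$ and $b\in G_s$. We claim that
\begin{equation}\label{eq:split}
U_s(b)\leq U_t(b)+\P[b\in\cT_r\,|\,\cF_s],
\end{equation}
where $r$ is treated as a fixed index in the conditional probability.

To see this, consider any continuation of the search from time $s$ in which $b\in\cC\setminus\cT_r$. Let $w$ be the last ancestor of $b$ discovered before time $s$. By (S2), $w$ is an ancestor of $z_s$. As $w\notin\cT_r$, we have $w\in\{z_0,\dots,z_t\}$. The tree path from $w$ to $b$ consists of edges that were unexamined at time $s$. These edges were also unexamined at time $t$. By (S1), the conditional probability that such edges connect $b$ to $\{z_0,\dots,z_t\}$ is at most $U_t(b)$. This proves \eqref{eq:split}.

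Let $J_r(a)\in\cF_r$ be the event that $r\leq T$, that the parent $z_{t(r)}$ of $z_r$ is not the root, and that $a\in\{z_{t(r)},\dots,z_{r-1}\}$. We have shown that
\[
\Phi^2\leq\sum_{a,b}h(a)h(b)\,\big(\alpha_{a,b}+2\beta_{a,b}\big),
\]
where
\begin{align*}
\alpha_{a,b}&=\sum_{t\geq1}U_t(a)U_t(b)\,\one_{\{\sigma(a,b,y)=t\}},\\
\beta_{a,b}&=\sum_r\one_{J_r(a)}\,U_{t(r)}(a)\sum_{s\geq r}\P[b\in\cT_r\,|\,\cF_s]\,\one_{\{\sigma(b,y)=s\}}.
\end{align*}
At most one $r$ satisfies both $J_r(a)$ and $b\in\cT_r$, and for this $r$ we have $t(r)=\sigma(a,b)$. Applying \eqref{eq:tel1} for each $r$, and then \eqref{eq:tel2}, we get
\[
\E[\beta_{a,b}]\leq\tau(b,y)\sum_r\E\big[\one_{J_r(a)}\,U_{t(r)}(a)\,\one_{\{b\in\cT_r\}}\big]\leq\tau(b,y)\,\tau(x,a)\,\tau(a,b).
\]
By (S1) and the FKG inequality, $U_t(a)U_t(b)\leq\P[a,b\in\cC\,|\,\cF_t]$. So \eqref{eq:tel2} and \eqref{eq:gladkov} give
\begin{align*}
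\E[\alpha_{a,b}]\leq\tau(x,a,b)\,\tau(a,b,y)&\leq8\,\tau(a,b)\sqrt{\tau(x,a)\tau(x,b)\tau(a,y)\tau(b,y)}\\
&\leq4\,\tau(a,b)\big(\tau(x,a)\tau(b,y)+\tau(x,b)\tau(a,y)\big).
\end{align*}
Summing over $a$ and $b$ gives \eqref{eq:second}.
\end{proof}

We will use the theorem in the following form.

\begin{corollary}\label{c:glue}
Let $\Lambda$ be a set of vertices of a finite graph. If $\tau(a,y)\geq\theta>0$ and $\sum_{b\in\Lambda}\tau(a,b)\leq\Xi$ for all $a\in\Lambda$, then for every $x$,
\[
\tau(x,y)\geq\frac{\theta}{40\,\Xi}\sum_{a\in\Lambda}\tau(x,a).
\]
\end{corollary}

\begin{proof}
Take $h(a)=\theta/\tau(a,y)\leq1$ on $\Lambda$ and $h=0$ elsewhere. Then $I_1=\theta\sum_{a\in\Lambda}\tau(x,a)$ and $I_2\leq\Xi\,I_1$.
\end{proof}

\section{Volume of crossing clusters}\label{s:vol}

We return to $\Z^d$ and assume (H) throughout this section. An {\it $n$-shell} is an annulus $\cA=A(k,k+n-1)$ with integers $n\geq1$ and $1\leq k\leq60n$. For a finite set $Z$ and $X,Y\subset Z$, we say that $\cA$ {\it separates $X$ and $Y$ in $Z$} if $\cA^{3n}\subset Z\setminus(X\cup Y)$, one of $X,Y$ lies in $B(k)$, and the other lies outside $B(k)$.

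\begin{proposition}\label{p:vol}
There is $c>0$ such that, whenever an $n$-shell $\cA$ separates $X$ and $Y$ in $Z$,
\[
\sum_{y\in\cA^n}\P[X\lr y\text{ in }Z]\geq c\,n^d\,\pi(n/4)\,\P[X\lr Y\text{ in }Z].
\]
\end{proposition}

We start with some elementary bounds. By independence,
\begin{equation}\label{eq:twoarms}
\tau(a,b)\leq\pi(|a-b|/2)^2 .
\end{equation}
Let $\chi(n)=\sum_y\P[0\lr y\text{ in }B(n)]$. Parts (i) and (ii) of the next lemma are essentially in \cite{BCKS}.

\begin{lemma}\label{l:basic}
Fix $L\geq1$.
\begin{itemize}
\item[(i)] For every $r>0$, the probability that some open path starts in $B(Lr)$ and has its ends at distance at least $r$ is at most $1-c$.
\item[(ii)] $\chi(n)\geq c\,r^d\pi(r)^2$ for $0<r\leq n/4$.
\item[(iii)] If $|\Lambda|\leq Ln^d$, then for all $a,b$,
\[
\sum_{y\in\Lambda}\tau(a,y)\leq C\chi(n),\qquad\sum_{y\in\Lambda}\tau(a,b,y)\leq C\,\pi(|a-b|/2)\,\chi(n).
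\]
\end{itemize}
\end{lemma}

\begin{proof}
(i) If $r<K+1$, close all edges touching $B(Lr)$. Otherwise cover $B(Lr)$ by at most $C$ balls $B(v,j)$ with $j=\lfloor r/(K+1)\rfloor$. A path as in the statement joins one of them to $S(v,Kj)$. By (H) and the FKG inequality, there is no such path with probability at least $\varepsilon^C$.

(ii) Since $\chi(n)\geq1$, we may take $r$ to be a positive integer. Let $W=\{a\in B(r):a\lr S(a,r)\}$, and let $N$ be the number of clusters of $B(2r)$ that meet $W$. By (i) and the BK inequality, $\E[N]\leq C$. We have
\[
|W|^2\leq N\cdot\big|\{(a,b)\in W^2:a\lr b\text{ in }B(2r)\}\big|.
\]
Taking square roots and applying the Cauchy--Schwarz inequality gives $(|B(r)|\pi(r))^2\leq C|B(r)|\chi(3r)$.

(iii) The probability that $a\lr y$, but not in $B(a,n)$, is at most $\pi(n/4)^2$. If $|a-y|\geq n/2$, this follows from \eqref{eq:twoarms}. Otherwise, cut a self-avoiding open path from $a$ to $y$ at a vertex outside $B(a,n)$ and use the BK inequality. So the first sum is at most $\chi(n)+Ln^d\pi(n/4)^2$, and (ii) applies. The second bound follows from the first, \eqref{eq:gladkov}, \eqref{eq:twoarms} and the Cauchy--Schwarz inequality.
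\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:vol}]
Put
\[
Q=\P[X\lr Y\text{ in }Z],\qquad V=\sum_{y\in\cA^n}\P[X\lr y\text{ in }Z],\qquad\chi=\chi(n),
\]
and assume that $Q>0$. Let $n_*$ be the smallest power of two with $n_*\geq122n$, so that $\cA$ has diameter at most $n_*$. In sums, $\rho$ and $\delta$ range over $1,2,4,\dots,n_*$. For $a,b\in\cA$, let $\rho(a,b)$ be the smallest of these numbers that is at least $|a-b|$. Define
\[
\Theta=\sum_\rho(\rho/n)^{1/2}\,\pi(\rho/4)\,\pi(\rho,2n).
\]
In Steps 1--4 we prove that
\begin{equation}\label{eq:key}
\Theta\,V\geq c\,\chi\,Q .
\end{equation}
In Step 5 we use this same inequality at smaller scales to bound $\Theta$.

\paragraph{Step 1: weights on the crossing path.}
Let $G$ be the graph induced on $Z$, with $X$ contracted to a root, and run the search of Section~\ref{s:glue}. Note that $G_1$ is a subgraph of $\Z^d$. If $\cC$ meets $Y$, let $\gamma$ be the tree path from the root to the first discovered vertex of $Y$. It visits all $n$ spheres that make up $\cA$. Put $\psi_a=1/n$ if $\cC$ meets $Y$ and $a$ is the first vertex of $\gamma$ on one of these spheres, and $\psi_a=0$ otherwise. Then $\sum_a\E[\psi_a]=Q$. For $t\geq1$, define a measure on $\cA$ by
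\[
m_t(a)=\E[\psi_a\,|\,\cF_t]\,\one_{\{a\in G_t\}} .
\]
Let $v\in\cA$. The ball $B(v,\rho)$ meets at most $3\rho$ spheres. If $\psi_a>0$ for some $a\in B(v,\rho)\cap G_t$, then the part of $\gamma$ after $a$ is an open path in $G_t$ which ends at distance more than $3n$ from $v$. By (S1),
\begin{equation}\label{eq:cap}
m_t(B(v,\rho))\leq M(\rho):=\frac{3\rho}{n}\,\pi(\rho,2n)\qquad\text{for all }t\geq1,\ v\in\cA .
\end{equation}
By the definition of $\Theta$,
\begin{equation}\label{eq:sumM}
\sum_{\rho\leq4\delta}M(\rho)\,\pi(\rho/4)\leq6\,(\delta/n)^{1/2}\,\Theta .
\end{equation}

Let $t_a$ be the time at which $a$ is discovered. Put $w(a)=m_{t_a}(a)$ if $a\in\cC$, and $w(a)=0$ otherwise. Since $\psi_a=0$ for $a\notin\cC$, we have $\E[w(a)\,|\,\cF_t]=m_t(a)$ on the event $\{a\in G_t\}$. In particular, $\sum_a\E[w(a)]=Q$ and
\[
\E[w(a)w(b)\,;\,t_a\leq t_b]=\E[w(a)\,m_{t_a}(b)].
\]
Group the vertices $b$ according to $\rho=\rho(a,b)$, and note that $\pi(|a-b|/2)\leq\pi(\rho/4)$. Then \eqref{eq:cap} and \eqref{eq:sumM} give
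\begin{equation}\label{eq:energy}
\sum_{|a-b|\leq4\delta}\E[w(a)w(b)]\,\pi(|a-b|/2)\leq12\,(\delta/n)^{1/2}\,\Theta\,Q .
\end{equation}

\paragraph{Step 2: first moment and truncation.}
For a random variable $F$ depending on a vertex $y$, write
\[
\EE[F]=\sum_{y\in\cA^n}\E[F\,;\,y\in\cC],\qquad\text{so that }\EE[1]=V.
\]
For $t\geq1$ with $y\in\cT_t$, let
\[
D_t=\{a:\sigma(a,y)=t,\ a\prec y\},\qquad\lambda_t=m_t(D_t).
\]
If $z_t=y$, then $D_t=\cT_t$. Otherwise $D_t=\{z_t,\dots,z_{r-1}\}$, where $z_r$ is the child of $z_t$ with $y\in\cT_r$. Thus the $D_t$ are disjoint subtrees, and they share no edge with the tree path from the root to $y$. For $a\in\cA$, the ball $B(a,n)$ lies in $\cA^n$ and in $G_1$. So \eqref{eq:order} and \eqref{eq:tel2} give
\begin{equation}\label{eq:first}
\EE\Big[\sum_t\lambda_t\Big]\geq\frac{\chi\,Q}{2d}.
\end{equation}

Let $\delta_t$ be the smallest of $1,2,4,\dots,n_*$ that is at least the $\ell^1$ diameter of $D_t$, or $n_*$ if there is none. We claim that
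\begin{equation}\label{eq:diag}
\EE\Big[\sum_{t:\,\delta_t=\delta}\lambda_t^2\Big]\leq C\,(\delta/n)^{1/2}\,\Theta\,\chi\,Q .
\end{equation}
Let $\mathcal N_\delta$ be a maximal $\delta$-separated subset of $\cA$. Every vertex lies in at most $C$ of the balls $B(v,2\delta)$, $v\in\mathcal N_\delta$. If $\delta_t=\delta$, then one of these balls contains $D_t\cap\cA$.

Fix such a ball $B$, and let $\omega'$ be an independent percolation configuration. Let $D'_t$ be the set of vertices that are connected to $y$ by $\omega'$ in $G_t$ but not in $G_{t+1}$. Given $\cF_t$, it has the same law as $\{a:\sigma(a,y)=t\}$, which contains $D_t$. Also $m_t(B\cap D'_t)=\E[w(B\cap D'_t)\,|\,\cF_t,\omega']$. The sets $D'_t$ are disjoint subsets of the $\omega'$-cluster of $y$ in $G_1$. By Jensen's inequality and independence,
\[
\sum_t\E\big[m_t(B\cap D_t)^2\big]\leq\sum_t\E\big[w(B\cap D'_t)^2\big]\leq\sum_{a,b\in B}\E[w(a)w(b)]\,\tau(a,b,y).
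\]
Summing over $y$ and $B$, and using Lemma~\ref{l:basic}(iii) and \eqref{eq:energy}, gives \eqref{eq:diag}.

Call $t$ {\it good} if $\lambda_t\leq C_1(\delta_t/n)^{1/4}\Theta$. By \eqref{eq:diag}, the other times contribute at most $CC_1^{-1}\chi Q\sum_\delta(\delta/n)^{1/4}$ to \eqref{eq:first}. The last sum is bounded, so we can fix $C_1$ such that
\begin{equation}\label{eq:firstgood}
\Phi=\sum_{t\text{ good}}\lambda_t\qquad\text{satisfies}\qquad\EE[\Phi]\geq\frac{\chi\,Q}{4d}.
\end{equation}
Now $\Phi^2$ is the sum of $m_t(a)m_s(b)$ over good $t,s$ and $a\in D_t\cap\cA$, $b\in D_s\cap\cA$. Call a term {\it close} if $|a-b|\leq32\max(\delta_t,\delta_s)$, and {\it distant} otherwise. Write $\Phi^2=\Sigma_{\rm close}+\Sigma_{\rm dist}$ accordingly.

\paragraph{Step 3: close terms.}
Let
\[
N_\delta=\max_{v\in\mathcal N_\delta}\big|\{t:\delta_t=\delta,\ D_t\cap B(v,33\delta)\neq\emptyset\}\big|,\qquad
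W=C_1\Theta\sum_\delta(\delta/n)^{1/4}N_\delta .
\]
For fixed $s$ and $b$, the sum of $m_t(a)$ over close terms with $\delta_t\geq\delta_s$ is at most $W$. Hence
\begin{equation}\label{eq:close}
\Sigma_{\rm close}\leq2\Phi W\leq\tfrac12\Phi^2+2W^2 .
\end{equation}
Since the $D_t$ are disjoint, $N_1\leq C$. If $\delta_t=\delta\geq2$, then from each vertex of $D_t$ there is a tree path in $D_t$ to a vertex at distance more than $\delta/4$. For different $t$, these paths are edge-disjoint from each other and from the tree path to $y$. By Lemma~\ref{l:basic}(i) and the BK inequality,
\[
\P[N_\delta\geq j,\ y\in\cC]\leq C(n_*/\delta)^d\,(1-c)^j\,\P[y\in\cC].
\]
Thus $\EE[N_\delta^2]\leq C\,V\log^2(2n_*/\delta)$, and Minkowski's inequality gives
\begin{equation}\label{eq:W}
\EE[W^2]\leq C\,\Theta^2\,V .
\end{equation}

\paragraph{Step 4: distant terms.}
For $a\in\cA$ and a scale $\rho$, let $\kappa=\kappa(a,\rho)$ be the first time after $t_a$ at which a vertex outside $B(a,\rho/4)$ is discovered. Set $\kappa=T+1$ if there is no such time or if $a\notin\cC$. Let $J\in\cF_\kappa$ be the event that
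\[
\kappa\leq T,\qquad t^*:=\sigma(a,z_\kappa)\geq1,\qquad z_{t^*},\dots,z_{\kappa-1}\in B(a,\rho/4).
\]
Put $\xi(a,\rho)=m_{t^*}(a)\one_J$. This variable is $\cF_\kappa$-measurable and does not depend on $y$.

Let $\cE$ be the event that $a$ is connected to the complement of $B(a,\rho/4)$. On $J$, it occurs in $G_{t^*}$. It does not occur in $G_{t^*+1}$: either $a=z_{t^*}$, or by (S2) the cluster of $a$ in $G_{t^*+1}$ is discovered between the times $t^*$ and $\kappa-1$. So $t^*=\sigma(\cE)$ on $J$, and \eqref{eq:tel2} gives
\begin{equation}\label{eq:xi}
\E[\xi(a,\rho)]\leq\E[\psi_a]\,\pi(\rho/4).
\end{equation}

Consider a distant term. Necessarily $t\neq s$, and by symmetry we take $t<s$. Let $\rho=\rho(a,b)$, so that $\delta_t,\delta_s<\rho/32$ and $|a-b|>\rho/2$. Then $D_t=\{z_t,\dots,z_{r-1}\}\subset B(a,\rho/4)$. On the other hand, $z_s\in D_s$, so $z_s\notin B(a,\rho/4)$. Hence $r\leq\kappa\leq s$. Since $z_s\in\cT_r$, also $z_\kappa\in\cT_r$. Therefore $J$ occurs and $t^*=t$. It follows that
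\[
\Sigma_{\rm dist}\leq2\sum_{a\in\cA}\sum_\rho\xi(a,\rho)\sum_{b\in B(a,\rho)\cap G_\kappa}\ \sum_{s\geq\kappa}m_s(b)\,\one_{\{\sigma(b,y)=s\}} .
\]
By \eqref{eq:tel1}, the innermost sum has conditional expectation at most $m_\kappa(b)\tau(b,y)$ given $\cF_\kappa$. We sum over $y$ using Lemma~\ref{l:basic}(iii), and over $b$ using \eqref{eq:cap}. With \eqref{eq:xi} and \eqref{eq:sumM}, this gives
\begin{equation}\label{eq:dist}
\EE[\Sigma_{\rm dist}]\leq C\,\chi\,Q\sum_\rho M(\rho)\,\pi(\rho/4)\leq C\,\Theta\,\chi\,Q .
\end{equation}

By \eqref{eq:close}, $\Phi^2\leq4W^2+2\Sigma_{\rm dist}$. The Cauchy--Schwarz inequality, \eqref{eq:firstgood}, \eqref{eq:W} and \eqref{eq:dist} now give
\[
\Big(\frac{\chi Q}{4d}\Big)^2\leq V\,\EE[\Phi^2]\leq C(\Theta V)^2+C(\Theta V)(\chi Q),
\]
which implies \eqref{eq:key}.

\paragraph{Step 5: induction on scales.}
Let $g(n)$ be the supremum of $n^d\pi(n/4)\,Q/V$ over all $n$-shells and all $X,Y,Z$ as in the proposition with $Q>0$. Since $V\geq Q$, it is finite. We must show that $g^*(n)=\max_{j\leq n}g(j)$ is bounded.

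For an integer $1\leq\rho\leq n/10$, the $\rho$-shell $A(5\rho,6\rho-1)$ separates $X=S(2n)$ and $Y=B(\rho)$ in $Z=B(2n)$. For this choice $Q=\pi(\rho,2n)$ and $V\leq C\rho^d\pi(n)$. Thus
\begin{equation}\label{eq:armQM}
\pi(\rho/4)\,\pi(\rho,2n)\leq C\,g(\rho)\,\pi(n).
\end{equation}
Let $\eta\in(0,1/10]$. We use \eqref{eq:armQM} for the terms of $\Theta$ with $\rho\leq\eta n$, and $\pi(\rho,2n)\leq1$ for the others. This gives
\[
\Theta\leq C\eta^{1/2}g^*(n)\,\pi(n)+C\pi(\eta n/4).
\]
By \eqref{eq:key}, and by Lemma~\ref{l:basic}(ii) with $r=n/4$ and $r=\eta n/4$,
\[
g(n)\leq\frac{Cn^d\pi(n/4)\,\Theta}{\chi(n)}\leq C\eta^{1/2}g^*(n)+C\eta^{-d},
\]
where $C$ depends on neither $n$ nor $\eta$. Choose $\eta$ with $C\eta^{1/2}\leq1/2$. Taking the maximum over scales up to $n$ gives $g^*(n)\leq2C\eta^{-d}$.
\end{proof}

\begin{corollary}\label{c:reg}
For $1\leq r\leq n$,
\[
\pi(r,n)\geq c\,(r/n)^{(d-1)/2}\qquad\text{and}\qquad\pi(n)\geq c\,(r/n)^{(d-1)/2}\,\pi(r).
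\]
\end{corollary}

\begin{proof}
We may take $r$ and $n$ to be integers. The first bound is classical; the argument goes back to \cite{BK}. At $p_c$, the box $[0,j]\times[0,3j]^{d-1}$ is crossed in the short direction with probability at least $c$, for every $j$ \cite[Theorem~5.1]{K82}. By a union bound, $\pi(4n,8n)\geq c$. Cover $S(6n)$ by at most $C(n/r)^{d-1}$ balls $B(v,r)$ with $v\in S(6n)$. A self-avoiding path from $B(4n)$ to $S(8n)$ contains two edge-disjoint paths from one of these balls to $S(v,n)$. By the BK inequality, $c\leq C(n/r)^{d-1}\pi(r,n)^2$.

For $r\leq n/40$, the second bound follows from the first and \eqref{eq:armQM} with $\rho=4r$, because $g$ is bounded. Larger $r$ follow by monotonicity, and the case $n<40$ is trivial.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

We assume (H) until the last part of the proof. By Corollary~\ref{c:reg}, $\pi(2n)\asymp\pi(n)$ and
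\begin{equation}\label{eq:sumpi}
\sum_{|z|\leq r}\pi(|z|/2)^2\leq C\,r\,n^{d-1}\pi(n)^2\qquad\text{for }1\leq r\leq2n .
\end{equation}
Parts (a)--(c) will follow from Proposition~\ref{p:vol} and the next statement.

\begin{proposition}\label{p:harnack}
Fix $L\geq1$. Let $m\geq1$ be an integer and $Z$ a finite set. Let $\Lambda$ satisfy $\Lambda^m\subset Z$, and suppose that any two vertices of $\Lambda$ are joined by a lattice path in $\Lambda$ of length at most $Lm$. For $X\subset Z$, write $u_X(a)=\P[X\lr a\text{ in }Z]$.
\begin{itemize}
\item[(i)] If $X$ is a single vertex or is disjoint from $\Lambda^m$, then
\[
\min_{a\in\Lambda}u_X(a)\geq c\,m^{-d}\sum_{a\in\Lambda}u_X(a).
\]
\item[(ii)] If $X$, $Y$ and $\Lambda^m$ are disjoint subsets of $Z$, then
\[
\P[X\lr Y\text{ in }Z]\geq\frac{c}{m^{2d}\pi(m)^2}\sum_{a\in\Lambda}u_X(a)\sum_{a\in\Lambda}u_Y(a).
\]
\end{itemize}
\end{proposition}

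For the proof we need a lemma on random walks. Let $\mu_0$ be the step distribution of the simple random walk on $\Z^d$ with holding probability $1/2$.

\begin{lemma}\label{l:walk}
For every $\alpha>0$ there are $k$, $n_0$ and $c>0$ with the following property. Let $n\geq n_0$, let $\mu$ be the uniform distribution on a set $\Gamma=-\Gamma\subset B(n)$ with $|\Gamma|\geq\alpha n^d$, and let $\nu=\mu*\mu*\mu_0$. Then $\nu^{*k}(z)\geq c\,n^{-d}$ for all $z\in B(n)$.
\end{lemma}

\begin{proof}
We integrate over the dual torus with its Haar probability measure, and write $\|\xi\|$ for the Euclidean distance from $\xi$ to $0$. We have $\hat\nu=\hat\mu^2\hat\mu_0\in[0,1]$. The function $f=(1-\hat\nu)^{1/2}$ is subadditive, since $2f(\xi)^2=\sum_z\nu(z)|1-e^{i\xi\cdot z}|^2$. Moreover,
\begin{equation}\label{eq:fourier}
c\|\xi\|\leq f(\xi)\leq Cn\|\xi\|,\qquad\int\hat\nu=\nu(0)\leq\alpha^{-1}n^{-d},
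\end{equation}
where the first inequality comes from the factor $\hat\mu_0$.

We claim that $f(\xi)\geq\eta\min(1,n\|\xi\|)$ for all $\xi$, if $\eta$ is small and $n\geq1/\eta$. Suppose that this fails at $\xi$. Then $0<\|\xi\|\leq C\eta$. The point $\zeta=\lceil1/(n\|\xi\|)\rceil\,\xi$ satisfies $1/n\leq\|\zeta\|\leq C\eta$ and $f(\zeta)\leq2\eta$. For a small $c_0=c_0(d)$, the balls of radius $c_0/n$ around the points $j\zeta$, $1\leq j\leq\eta^{-1/2}$, are disjoint, and $f\leq1/2$ on them. So $\int\hat\nu\geq c\,\eta^{-1/2}n^{-d}$. For small $\eta$ this contradicts \eqref{eq:fourier}.

Fix such an $\eta$. The upper bound on $f$ gives $\nu^{*k}(0)=\int\hat\nu^k\geq c\,k^{-d/2}n^{-d}$. For $z\in B(n)$, the claim gives
\begin{align*}
\nu^{*k}(0)-\nu^{*k}(z)&\leq\int_{\|\xi\|\leq1/n}e^{-k\eta^2n^2\|\xi\|^2}n^2\|\xi\|^2+2(1-\eta^2)^{k-1}\int\hat\nu\\
&\leq C\big(k^{-d/2-1}+e^{-ck}\big)n^{-d}.
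\end{align*}
The constants do not depend on $k$, so it remains to take $k$ large.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:harnack}]
(i) Consider the symmetric set
\[
\Gamma=\{z\in B(n):\P[0\lr z\text{ in }B(n)]\geq c_1\pi(n)^2\}.
\]
By Lemma~\ref{l:basic}(ii), $\chi(n)\geq c\,n^d\pi(n)^2$. By \eqref{eq:twoarms} and \eqref{eq:sumpi}, we can choose $\eta$ and $c_1$ so small that, for large $n$, the vertices of $B(\eta n)$ and the vertices outside $\Gamma$ together contribute at most half of $\chi(n)$. Every other vertex contributes at most $\pi(\eta n/2)^2\leq C\pi(n)^2$. So $|\Gamma|\geq\alpha n^d$ for some $\alpha>0$ and all large $n$. Take $\mu$, $\nu$ and $k$ from Lemma~\ref{l:walk}, and set $n=\lfloor m/(4k+1)\rfloor$.

Write $u=u_X$. By the FKG inequality, $u(y)\geq p_c\,u(y')$ for neighbors $y,y'\in Z$. This proves (i) for bounded $m$, so we assume that $n$ is large.

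Consider the graph induced on $Z$ with $X$ contracted to a vertex, and let $B(y,2n)\subset\Lambda^m$. The contraction does not affect this ball, so \eqref{eq:twoarms} holds in the contracted graph for $a,b\in B(y,n)$. Apply Corollary~\ref{c:glue} to the set $y+\Gamma$. We may take $\theta=c_1\pi(n)^2$ and, by \eqref{eq:sumpi}, $\Xi=Cn^d\pi(n)^2$. We obtain the mean value inequality
\[
u(y)\geq c\,(\mu*u)(y).
\]
We also have $u(y)\geq p_c\,(\mu_0*u)(y)$. We apply the first inequality $2k$ times and the second $k$ times, which is allowed if $B(y,4kn)\subset\Lambda^m$. By Lemma~\ref{l:walk},
\begin{equation}\label{eq:meanvalue}
u(y)\geq c\,n^{-d}\sum_{a\in B(y,n)}u(a)\qquad\text{for all }y\in\Lambda^n .
\end{equation}
Let $\bar u(y)$ be the average of $u$ over $B(y,n/4)$. If $y,y'\in\Lambda$ and $|y-y'|\leq n/2$, then \eqref{eq:meanvalue} shows that $u\geq c\,\bar u(y)$ on $B(y',n/4)$. Any two vertices of $\Lambda$ are linked by at most $C$ such steps, so $\min_\Lambda u\geq c\max_\Lambda\bar u$. Since $\Lambda$ is covered by at most $C$ balls $B(y,n/4)$ with $y\in\Lambda$, this gives (i).

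(ii) Contract $X$ and $Y$ to two vertices. In the resulting graph, vertices $a,b\in\Lambda$ are connected with probability at most $\pi(\min(|a-b|/2,m))^2$. By \eqref{eq:sumpi} and $|\Lambda|\leq Cm^d$, Corollary~\ref{c:glue} applies with $\Xi=Cm^d\pi(m)^2$. By (i), we may take $\theta=c\,m^{-d}\sum_\Lambda u_Y$.
\end{proof}

\paragraph{Proof of (a).}
If $m<10$, then all edges of the connected set $A(m,4m)$ are open with probability at least $c$, and \eqref{eq:QM} follows from the FKG inequality.

Let $m\geq10$ and $n=\lfloor m/10\rfloor$, so that $10n\leq m\leq20n$. The $n$-shell with inner radius $m+4n$ separates $X$ and $S(2m)$ in $Z$. The $n$-shell with inner radius $3m$ separates $Y$ and $S(2m)$ in $Z$. The $n$-neighborhoods of both shells lie in $\Lambda=A(m+3n,3m+2n)$. By Proposition~\ref{p:vol},
\[
\sum_{a\in\Lambda}u_X(a)\geq c\,n^d\pi(n)\,\P[X\lr S(2m)\text{ in }Z],
\]
and the same holds for $Y$. We have $\Lambda^n\subset Z\setminus(X\cup Y)$. Since $d\geq2$, any two vertices of $\Lambda$ are joined in $\Lambda$ by a path of length at most $Cn$. So Proposition~\ref{p:harnack}(ii), applied at scale $n$, gives \eqref{eq:QM}.

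\paragraph{Proof of (b).}
Choose disjoint closed $\ell^1$ balls in $O$ and $O'$, with the same radius $20r$ and with centers $o$ and $o'$. Let $N$ be large, $n=\lfloor rN\rfloor$, and let $v,v'$ be lattice points nearest to $No,No'$. Put $Z=N\Omega\cap\Z^d$, $X=B(v,n)$ and $Y=B(v',n)$.

After translation by $-v$, the $n$-shell with inner radius $5n$ separates $X$ and $S(v,10n)$ in $Z$. By Proposition~\ref{p:vol} and Corollary~\ref{c:reg},
\[
\sum_{a\in A(v,4n,7n)}u_X(a)\geq c\,n^d\pi(n)\,\pi(n,10n)\geq c\,n^d\pi(n),
\]
and the same holds for $Y$ and $v'$.

Removing the closed balls of radius $2r$ around $o$ and $o'$ leaves $\Omega$ connected. Fix a polygonal curve in the remaining set which joins the spheres of radius $5r$ around $o$ and $o'$. Let $\Lambda$ consist of $A(v,4n,7n)$, $A(v',4n,7n)$ and a lattice path following the curve dilated by $N$. For a small fixed $r'>0$, Proposition~\ref{p:harnack}(ii) applies with $m=\lfloor r'N\rfloor$ and with $L$ independent of $N$. Since $m\asymp n$, it gives $\P[X\lr Y\text{ in }Z]\geq c$.

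For the box, take $\Omega=(-1,a_1+1)\times\prod_{i\geq2}(0,a_i)$, and let $O$ and $O'$ be the parts of $\Omega$ with $x_1<0$ and $x_1>a_1$. This gives the lower bound. The upper bound follows from Lemma~\ref{l:basic}(i).

\paragraph{Proof of (c).}
Let $n=|x|\geq1$. By \eqref{eq:twoarms}, $\tau(0,x)\leq C\pi(n)^2$. Proposition~\ref{p:harnack}(i) with $X=\{0\}$, $\Lambda=B(n)$, $m=n$ and $Z=B(2n)$ gives $\tau(0,x)\geq c\,n^{-d}\chi(n)\geq c\,\pi(n)^2$.

For the volume, Markov's inequality and \eqref{eq:sumpi} give
\[
\P\big[|C(0)|\geq n^d\pi(n)\big]\leq\pi(n)+\frac{1}{n^d\pi(n)}\sum_{a\in B(n)}\tau(0,a)\leq C\pi(n).
\]
For the lower bound, let $W=|C(0)\cap A(n,2n)|$. Then $\P[W>0]\leq\pi(n)$ and $\E[W]\geq c\,n^d\pi(n)^2$. By \eqref{eq:gladkov}, \eqref{eq:twoarms} and Corollary~\ref{c:reg},
\[
\E[W^2]\leq C\,n^d\pi(n)^2\sum_{|z|\leq4n}\pi(|z|/2)\leq C\,n^{2d}\pi(n)^3 .
\]
Values of $W$ below $\E[W]/(2\pi(n))$ contribute at most half of $\E[W]$. So the Cauchy--Schwarz inequality gives $\P[W\geq c_2n^d\pi(n)]\geq c\,\pi(n)$ for some $c_2>0$. By Corollary~\ref{c:reg}, there is an integer $L$ such that $c_2(Ln)^d\pi(Ln)\geq n^d\pi(n)$ for all $n$. Applying the last bound at scale $Ln$ completes the proof of (c).

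\paragraph{Equivalence of (H) and (U).}
By Lemma~\ref{l:basic}(i), (H) implies (U). For the converse we use a block argument. Suppose that (U) holds and (H) fails, and let $\eta>0$ be small, depending only on $d$.

For integers $s,J\geq1$, let $F(v)$ be the event that one of the disjoint annuli $A(v,3^js,2\cdot3^js)$, $0\leq j<J$, has at most one crossing cluster. By (U) and independence, we can fix $J$ such that $\P[F(v)]\geq1-\eta$ for all $s$. Put $L=3^J$. On $F(v)$, any two open paths from $B(v,s)$ to $S(v,Ls)$ belong to the same cluster.

Since (H) fails, $\sup_s\pi(s,4Ls)=1$. The sphere $S(4Ls)$ is covered by balls $B(z,s)$ with $z\in S(4Ls)$, whose number is bounded uniformly in $s$. By the FKG inequality, there are therefore $s$ and $z\in S(4Ls)$ such that
\begin{equation}\label{eq:block}
\P[B(s)\lr B(z,s)\text{ in }B(4Ls)]\geq1-\eta .
\end{equation}
Let $z'$ be the image of $z$ under a quarter turn in a coordinate plane that involves a coordinate of $z$ of largest modulus. Then \eqref{eq:block} also holds for $z'$, and $0\leq z\cdot z'\leq(1-1/d)\,z\cdot z$. Hence $|iz+jz'|\geq c(d)\,Ls\,(|i|+|j|)$ for all integers $i,j$.

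View $\Z z+\Z z'$ as a square lattice. Call an edge $\{v,v+z\}$ good if $F(v)$, $F(v+z)$ and the translate by $v$ of the event in \eqref{eq:block} all occur. Treat the edges $\{v,v+z'\}$ in the same way. The range of dependence of this process is bounded in terms of $d$ alone, and an infinite path of good edges yields an infinite open cluster in $\Z^d$. Each edge is good with probability at least $1-3\eta$. By continuity, this probability exceeds $1-4\eta$ at some $p<p_c$. If $\eta$ is small enough, the good edges then percolate \cite{LSS}, contradicting the definition of $p_c$. The proof of Theorem~\ref{thm:main} is complete.\qed

\begin{remark}
\begin{enumerate}
\item[(1)] Theorem~\ref{thm:main} reduces the conjecture of \cite{BS} at $p_c$, the RSW theorem, and the relations in (c) to the single inequality (H). Proving (H) for $d=3,4,5$ remains open.
\item[(2)] We have treated only $p=p_c$, which is the case required in the second assertion of \cite[Theorem~1.1]{BS}. The full assumption (A2) of \cite{BS} also asks for \eqref{eq:QM} uniformly for $p$ slightly above $p_c$. There (H) fails at large scales, and Lemma~\ref{l:basic}(i) would need a substitute.
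\end{enumerate}
\end{remark}

\end{document}
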